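\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Steady Euler Flows without Continuous Symmetry\\ on the Flat Three-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

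\begin{abstract}
We consider steady solutions of the incompressible $3d$ Euler equations with periodic boundary conditions. The periodic version of Grad's conjecture predicts that an analytic solution with non-constant Bernoulli function has a continuous symmetry.

We show that this is false. On the cubic torus $\T^3$ there is an explicit, infinite-dimensional family of analytic steady flows with nested Bernoulli tori and with no continuous symmetry, not even a local one. These flows accumulate at the Kolmogorov flows, and many of them have no mirror symmetry either. Unlike in the recent counterexamples in solid tori, there is no boundary whose shape could break the symmetry.

The streamlines of our examples lie in parallel planes, and we classify the smooth steady flows with this property. On an arbitrary flat torus, such a flow is either of our explicit form or locally translation invariant on an open dense set. The first case occurs precisely when the period lattice contains three mutually orthogonal vectors. We also determine all local forms of such flows, without any assumption of periodicity.
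\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}
Steady flows of an ideal fluid are much harder to come by in three dimensions than in two. They are the solutions of
\begin{equation}\label{eq:euler}
 U\cdot\nabla U+\nabla p=0,\qquad \nabla\cdot U=0,
\end{equation}
where $U$ is the velocity and $p$ the pressure. In terms of the \emph{Bernoulli function} $H:=\frac12|U|^2+p$, the first equation reads
\begin{equation}\label{eq:bern}
 U\times\curl U=\nabla H.
\end{equation}
The same system thus describes a plasma at rest, with magnetic field $U$ and plasma pressure $-H$. We are concerned with periodic solutions, that is, with \eqref{eq:euler} on a flat torus $\T^3_\Lambda:=\R^3/\Lambda$ for a lattice $\Lambda$. The basic case is the cubic torus $\T^3:=\R^3/(2\pi\Z)^3$.

\paragraph{Steady flows and symmetry.}
By a theorem of Arnold \cite{Arnold,AK}, analytic steady flows on a closed three-manifold are of two kinds. If $H$ is constant, then $U$ is a \emph{Beltrami field}. The eigenfields of the curl give many examples, and they need not have any symmetry. If $H$ is not constant, then away from a proper analytic subset the manifold is fibered by invariant tori. The standard way to produce flows of this second kind is to impose a continuous symmetry, which reduces \eqref{eq:euler} to a scalar elliptic equation. Grad \cite{Grad67,Grad85} argued that, apart from isolated solutions and solutions with a mirror plane, there should be no others. A precise conjecture for toroidal and cylindrical domains was formulated in \cite{CDG}.

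For domains with boundary, much is now known. Lortz \cite{Lortz} found toroidal equilibria with a mirror plane and no continuous symmetry, and his method was extended to periodic cylinders with wavy walls in \cite{DEG}. Explicit non-symmetric solutions around a straight axis were given by Salat and Kaiser \cite{SK,KS}; see \cite{DEG} also for earlier work of Woolley. Very recently, the conjecture was disproved in solid tori by G\'omez-Serrano, Liehr and Taylor \cite{GLT} and by Landreman \cite{Landreman}. There are by now analytic counterexamples with trivial symmetry group \cite{dLS} and smooth ones of every knot type \cite{EPP}. In these constructions the domain is itself not symmetric. Similarly, on a Riemannian manifold one can destroy the symmetries of an equilibrium by changing the metric \cite{CDP}.

\paragraph{The periodic problem.}
On a flat torus there is neither a boundary nor a metric to adjust, so that any loss of symmetry has to be spontaneous. The periodic version of Grad's conjecture is the affirmative answer to the following question.
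\begin{quote}
\emph{Must an analytic steady flow on a flat three-torus with non-constant Bernoulli function have a continuous symmetry?}
\end{quote}
Analyticity is the setting of Arnold's theorem, and it also excludes trivial answers. For example, several copies of Gavrilov's compactly supported vortex \cite{Gavrilov} can be placed in a box with different axes. The resulting smooth flow has no global continuous symmetry, although each piece is axisymmetric.

To our knowledge the question has remained open, and the available results on $\T^3$ point towards rigidity. Steady flows with finitely many Fourier modes are Beltrami or essentially two-dimensional \cite{KY}, and there are analytic steady flows near which all analytic steady flows lie in a six-dimensional linear space \cite{EKP}. We show here that the answer is nevertheless negative, and we determine exactly how far the mechanism behind our examples reaches.

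\subsection{Main Results}
We write points of $\R^3$ as $(x,z)$ with $x=(x_1,x_2)$, and set $\nabla^\perp:=(-\de_2,\de_1)$. Smooth means $C^\infty$. Let $k,l\in\R^2$ be linearly independent, let $a,b:\R\to(0,\infty)$ be smooth and non-constant, and assume that
\begin{equation}\label{eq:conditions}
 |k|=|l|,\qquad a(z)b(z)\ \text{ is constant}.
\end{equation}
We then call
\begin{equation}\label{eq:twowave}
 U=(\nabla^\perp\Psi,0),\qquad \Psi(x,z)=a(z)\cos(k\cdot x)+b(z)\cos(l\cdot x),
\end{equation}
and any image of it under a rigid motion, a \emph{modulated two-wave flow}.

\paragraph{Existence.}
Our first result answers the above question.

\begin{theorem}[Non-symmetric steady flows on $\T^3$]\label{thm:exist}
In \eqref{eq:conditions}--\eqref{eq:twowave}, let $k,l\in\Z^2$ and let $a$ be analytic and $2\pi$-periodic. Then $U$ is an analytic solution of \eqref{eq:euler} on $\T^3$ with the following properties.
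\begin{enumerate}[label=\textnormal{(\roman*)}]
 \item The Bernoulli function $H$ is not constant. It attains its minimum on finitely many circles, each of which is surrounded by nested regular level tori.
 \item No non-zero Killing field on a connected open subset of $\T^3$ preserves $U$ or $H$.
 \item Assume in addition that $k\cdot l\neq0$, that $a>b$ everywhere, and that $a$ is not even about any point. Then every isometry of $\R^3$ that takes $U$ to $\pm U$ has the form $(x,z)\mapsto(\pm x+x_0,z+z_0)$. In particular, $U$ has no mirror symmetry.
\end{enumerate}
Every Kolmogorov flow $(\sin(Nx_2),0,0)$, $N\geq1$, is a limit of such flows, uniformly on every complex strip. For $N=5$ they can be chosen to satisfy the assumptions of \textnormal{(iii)}.
\end{theorem}

The simplest instance, which can be checked at a glance, is
\[
 U=\big(\e^{\sin z}\sin x_2,\ -\e^{-\sin z}\sin x_1,\ 0\big),\qquad p=-\cos x_1\cos x_2 .
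\]
Since the function $a$ is free, none of these solutions is isolated. Those in (iii) thus avoid all the exceptions allowed by Grad.

\begin{proof}[On the proof of Theorem \ref{thm:exist} (see Section \ref{sec:exist})]
We call a solution of \eqref{eq:euler} \emph{layered} if $U\cdot n\equiv0$ for some constant unit vector $n$. In coordinates with $n=e_3$ we have $U=(v,0)$, and \eqref{eq:euler} becomes
\begin{equation}\label{eq:layered}
 v\cdot\nabla_x v+\nabla_x p=0,\qquad \nabla_x\cdot v=0,\qquad \de_zp=0 .
\end{equation}
A layered flow is therefore a curve of planar steady flows $v(\cdot,z)$, its \emph{layers}, that all have the same pressure. This is the principle behind the solutions of Salat and Kaiser \cite{SK}, whose layers are linear vector fields and hence unbounded.

To find periodic layers we use the fact that on special tori a sinusoidal shear shares its Laplace eigenvalue with a second, transversal one. This degeneracy was used in \cite{CZEW} to construct planar steady states near the Kolmogorov flow. Every linear combination of the two shears is steady. Since each shear alone has constant pressure, the pressure of the combination depends only on the \emph{product} of the two amplitudes, and their ratio is free to vary with $z$.
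\end{proof}

\paragraph{Rigidity.}
It is natural to ask whether other planar flows can be stacked in this way, for instance those with a nonlinear relation between vorticity and stream function. Our second result shows that they cannot. It requires neither analyticity nor closeness to a given flow, and the direction $n$ need not be rational.

\begin{theorem}[Rigidity of periodic layered flows]\label{thm:rigid}
Let $U$ be a smooth layered solution of \eqref{eq:euler} on a flat torus $\T^3_\Lambda$. Then one of the following holds.
\begin{enumerate}[label=\textnormal{(\roman*)}]
 \item $U$ is a modulated two-wave flow.
 \item Every point of an open dense set has a neighborhood on which $e\cdot\nabla U=0$ for some constant vector $e\neq0$.
\end{enumerate}
In particular, an analytic layered flow on $\T^3_\Lambda$ is a modulated two-wave flow or is invariant under the translations along some line.
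\end{theorem}

This determines the tori on which layered flows can break the symmetry.

\begin{corollary}\label{cor:lattice}
A flat torus $\T^3_\Lambda$ carries an analytic layered steady flow without continuous symmetry if and only if $\Lambda$ contains three mutually orthogonal non-zero vectors. Every such flow has non-constant Bernoulli function.
\end{corollary}

The condition holds for every rectangular box. By Gram--Schmidt it also holds for every lattice with rational Gram matrix. The periodic version of Grad's conjecture therefore fails on a dense set of flat tori.

Behind Theorem \ref{thm:rigid} lies a local classification. Layered flows are classical objects, known as \emph{pseudo-plane motions of the first kind} \cite{Berker}, and exact solutions have been sought within various special classes, such as quadratic stream functions \cite{Sun}. The next result gives the full list in the steady inviscid case. Here $\xi^\perp:=(-\xi_2,\xi_1)$, and the dot product is extended bilinearly to $\CC^2$.

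\begin{theorem}[Local forms of layered flows]\label{thm:local}
Let $(v,p)$ be a smooth solution of \eqref{eq:layered} in an open set $\Omega\subset\R^3$. Then an open dense subset of $\Omega$ is covered by cylinders $D\times I$, with $D$ a disc and $I$ an interval, on each of which one of the following holds.
\begin{enumerate}[label=\textnormal{(\alph*)}]
 \item $v$ does not depend on $z$.
 \item $p$ is constant and every layer is a parallel shear flow.
 \item There are $d\in\{0,1\}$ and a nowhere vanishing field $S(x)=\mu x+s_0$, with $\mu\in\R$ and $s_0\in\R^2$, such that $S$ is parallel to $\nabla p$ and $S\cdot\nabla_xv=d\,v$.
 \item There are linearly independent $k_\pm\in\CC^2$ and $\lambda\in\R$ such that
 \begin{equation}\label{eq:typed}
  v=a(z)f_+(k_+\cdot x)\,k_+^\perp+a(z)^{-1}f_-(k_-\cdot x)\,k_-^\perp,\qquad (k_\pm\cdot k_\pm)f_\pm''=\lambda f_\pm .
 \end{equation}
 Either $a,k_\pm,f_\pm$ are all real, or $f_\pm$ are holomorphic, $|a|=1$ and the two summands are complex conjugates.
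 \item After a rotation of the $x$-plane, for some $\lambda\in\R$,
 \begin{equation}\label{eq:typee}
  v=\big(f(x_1),\ h(x_1)-x_2f'(x_1)+a(z)f(x_1)\big),\qquad f''=\lambda f,\quad h''=\lambda h .
 \end{equation}
\end{enumerate}
Conversely, the fields in \textnormal{(d)} and \textnormal{(e)} solve \eqref{eq:layered} for every smooth $a$ of the stated kind.
\end{theorem}

\begin{remark}
In case (c) with $\mu\neq0$ all layers are homogeneous of the same degree about the same center. For $\mu=0$ they have the form $\e^{\gamma x_2}\hat v(x_1,z)$ after a rotation. In both cases \eqref{eq:layered} reduces to ordinary differential equations; see \cite{LS} for the homogeneous solutions. The flows of \cite{SK} are those of degree one. Case (d) with $k_\pm\cdot k_\pm=0$ gives the laminated force-free fields of Low \cite{Low}. Other entries may also occur in the large literature on exact solutions. The content of Theorem \ref{thm:local} is that the list is complete.
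\end{remark}

\begin{proof}[On the proofs of Theorems \ref{thm:rigid} and \ref{thm:local} (see Sections \ref{sec:local} and \ref{sec:rigid})]
We show that the planar steady flows with a given pressure satisfy a \emph{linear} first order system. Where the gradient lines of $p$ are curved, its solution space has dimension at most two. If this space contains a whole curve of flows with pressure $p$, then all of its elements are steady, and their pressure is $p$ times a quadratic form. The null vectors of this form are shear flows, which leads to (d) and (e). Straight gradient lines lead to (c).

On a torus, the set where $\nabla p\neq0$ and the layers differ is invariant under the gradient flow of $p$. If it is not empty, an integral identity shows that $\Delta p>0$ somewhere in it. This sign, together with boundedness, leaves only the real case of (d). A continuation argument then extends the local formula to all of space.
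\end{proof}

\subsection{Perspectives}
We mention two questions that our results leave open.

\paragraph{Flows with twist.}
Modulated two-wave flows have lines of stagnation points and a half-turn symmetry, and their streamlines are plane curves. They do not address the refinement of Grad's conjecture proposed in \cite{DEG}, which asks for ergodic motion on almost all invariant tori. In solid tori such flows exist \cite{Landreman,EPP}. On $\T^3$ we know neither of an analytic non-symmetric example of this kind, nor of one without zeros. By Theorem \ref{thm:rigid}, it could not be layered.

\paragraph{Generic lattices.}
The lattices in Corollary \ref{cor:lattice} are dense, but their Gram matrices lie in countably many proper linear subspaces. It remains possible that the periodic version of Grad's conjecture holds on almost every flat torus. We prove this only within the class of layered flows.

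\subsection{Plan of the Article}
Theorem \ref{thm:exist} is proved in Section \ref{sec:exist}. In Section \ref{sec:local} we derive the linear system for flows with a given pressure and deduce Theorem \ref{thm:local}. Section \ref{sec:rigid} contains the global arguments that give Theorem \ref{thm:rigid} and Corollary \ref{cor:lattice}.

\section{Non-symmetric Steady Flows on \texorpdfstring{$\T^3$}{T3}}\label{sec:exist}
In this section $U$ is given by \eqref{eq:conditions}--\eqref{eq:twowave} and regarded as a vector field on $\R^3$. We abbreviate
\[
 \kappa:=|k|=|l|,\qquad c:=ab,\qquad \theta_1:=k\cdot x,\qquad \theta_2:=l\cdot x,
\]
so that $(\theta_1,\theta_2,z)$ are linear coordinates. Theorem \ref{thm:exist} rests on the following two statements.

\begin{proposition}\label{prop:solution}
The field $U$ solves \eqref{eq:euler}, with
\begin{equation}\label{eq:pH}
 p=-c\,\big(\kappa^2\cos\theta_1\cos\theta_2+k\cdot l\,\sin\theta_1\sin\theta_2\big),\qquad H=\frac{\kappa^2}{2}\big(a^2+b^2-\Psi^2\big).
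\end{equation}
The minimum of $H$ is $-\kappa^2c$. It is attained exactly on the discrete family of vertical lines
\[
 \mathcal{L}:=\{\cos\theta_1=\cos\theta_2=\pm1\}.
\]
Each component of $\{H<\kappa^2c\}$ contains one of these lines, and the rest of the component is foliated by regular level cylinders of $H$ around it.
\end{proposition}

\begin{proposition}\label{prop:symmetry}
If $a$ is analytic, no non-zero Killing field on a connected open subset of $\R^3$ preserves $U$ or $H$. Under the assumptions of Theorem \ref{thm:exist}\textnormal{(iii)}, every isometry taking $U$ to $\pm U$ has the form $(x,z)\mapsto(\pm x+x_0,z+z_0)$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:solution}}
The field $v=\nabla^\perp\Psi$ is divergence-free in $x$. Since $\Delta_x\Psi=-\kappa^2\Psi$, we have
\[
 v\cdot\nabla_xv=\tfrac12\nabla_x|\nabla_x\Psi|^2-\Delta_x\Psi\,\nabla_x\Psi=\tfrac12\nabla_x\big(|\nabla_x\Psi|^2+\kappa^2\Psi^2\big).
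\]
Expanding the squares gives
\[
 \tfrac12\big(|\nabla_x\Psi|^2+\kappa^2\Psi^2\big)=\tfrac{\kappa^2}{2}(a^2+b^2)-p,
\]
with $p$ as in \eqref{eq:pH}. The first term on the right does not depend on $x$, and $p$ does not depend on $z$ because $c$ is constant. This proves \eqref{eq:layered} and the formula for $H$. The claim about the minimum follows, since $|\Psi|\leq a+b$ with equality exactly on $\mathcal{L}$.

Next, $H<\kappa^2c$ is equivalent to $|\Psi|>|a-b|$. The shift of $(\theta_1,\theta_2)$ by $(\pi,\pi)$ reverses the sign of $\Psi$, and $\Psi\leq|a-b|$ whenever $\cos\theta_1=-1$ or $\cos\theta_2=-1$. It thus suffices to describe $\{\Psi>|a-b|\}$ inside the square $|\theta_1|,|\theta_2|<\pi$. There we use the coordinates
\[
 y_1=\sqrt{2a}\,\sin(\theta_1/2),\qquad y_2=\sqrt{2b}\,\sin(\theta_2/2),\qquad\text{in which}\quad \Psi=a+b-|y|^2 .
\]
At each height the set in question is the disc $|y|^2<2\min(a,b)$, which lies in the range of these coordinates. For $|h|<\kappa^2c$, the level $\{H=h\}$ meets this disc in the circle
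\[
 |y|^2=a+b-\sqrt{a^2+b^2-2h/\kappa^2}.
\]
On this circle $\nabla_xH=-\kappa^2\Psi\nabla_x\Psi\neq0$. \qed

\subsection{Proof of Proposition \ref{prop:symmetry}}
An isometry $\Phi$ of $\R^3$ that takes $U$ to $\pm U$ preserves $|U|$ and $U\cdot\nabla U=-\nabla p$. Hence $H\circ\Phi-H$ is constant, and comparing minima shows that $H\circ\Phi=H$.

Let $Z$ be a Killing field that preserves $U$ or $H$ on a connected open set. It extends to an affine Killing field on $\R^3$, and by analyticity the identity $[Z,U]=0$, respectively $Z\cdot\nabla H=0$, holds everywhere. In either case the flow of $Z$ preserves $H$, and therefore each line of $\mathcal{L}$. The horizontal part of $Z$ is then an affine map that vanishes on $\mathcal{L}$. Since $\mathcal{L}$ is not contained in a plane, $Z$ is vertical everywhere. A vertical Killing field is constant, so $Z=\tau e_3$. On the line $(\theta_1,\theta_2)=(\pi/2,0)$ we have $H=\kappa^2a(z)^2/2$, which is not constant. Thus $\tau=0$.

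For the second claim, let $\Phi$ take $U$ to $\pm U$. It permutes the lines of $\mathcal{L}$, so
\[
 \Phi(x,z)=(Rx+x_0,\sigma z+z_0),\qquad R\in O(2),\quad\sigma=\pm1 .
\]
The relation $\Phi_*U=\pm U$ gives $\nabla_x(\Psi\circ\Phi)=\pm\nabla_x\Psi$. Both functions have zero mean in $x$, so $\Psi\circ\Phi=\pm\Psi$. At each height, both sides are sums of two plane waves whose amplitudes differ, because $a>b$. Matching the larger and the smaller waves yields
\[
 R^Tk=\pm k,\qquad R^Tl=\pm l,\qquad a(\sigma z+z_0)=a(z).
\]
Since $a$ is not even about any point, $\sigma=1$. Since $R^Tk\cdot R^Tl=k\cdot l\neq0$, the first two signs agree, and $R=\pm\mathrm{Id}$. \qed

\subsection{Proof of Theorem \ref{thm:exist}}
Under the assumptions of the theorem, $U$ and $p$ are analytic and periodic. A non-zero horizontal period shifts $(\theta_1,\theta_2)$ by a non-zero element of $(2\pi\Z)^2$. The lines and cylinders of Proposition \ref{prop:solution} therefore project to embedded circles and tori, which proves (i). Statements (ii) and (iii) follow from Proposition \ref{prop:symmetry}.

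To approximate the Kolmogorov flows, let $\rho(z):=\sin z+\sin 2z$ and take
\[
 k=(0,N),\qquad l=(N,0),\qquad a=N^{-1}\e^{\eps\rho},\qquad b=\eps N^{-1}\e^{-\eps\rho},\qquad\eps>0 .
\]
Then $U$ is entire, and $U-(\sin(Nx_2),0,0)=O(\eps)$ on every set where the imaginary parts of the variables are bounded. For $N=5$ we may take $l=(3,4)$ instead, so that $k\cdot l\neq0$. For small $\eps$ we have $a>b$. Finally, $\sin z$ is even only about the points of $\frac\pi2+\pi\Z$, and $\sin2z$ only about those of $\frac\pi4+\frac\pi2\Z$. Hence $\rho$ and $a$ are not even about any point. \qed

\section{Local Structure of Layered Flows}\label{sec:local}
We now study planar steady flows that share a pressure. In this section $\nabla$ and $\Delta$ act on $x$ only, and $\xi\wedge\eta:=\xi_1\eta_2-\xi_2\eta_1$. To the pressure $p=p(x)$ we associate
\begin{equation}\label{eq:notation}
 g:=\nabla p,\qquad M:=\nabla^2p,\qquad q:=\tfrac12\Delta p,\qquad W:=Mg\wedge g,
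\end{equation}
and, at each point $x$, the quadratic form
\begin{equation}\label{eq:K}
 K_x(\xi):=q\,(\xi\wedge M\xi)-(\xi\cdot\nabla q)\,(\xi\wedge g),\qquad\xi\in\R^2 .
\end{equation}
Where $g\neq0$, the quantity $W/|g|^3$ is, up to sign, the curvature of the gradient lines of $p$. The next two propositions treat curved and straight gradient lines, respectively. In both, $(v,p)$ is a smooth solution of \eqref{eq:layered} on $D\times I$, where $D$ is an open disc and $I$ is an open interval, possibly all of $\R$.

\begin{proposition}\label{prop:curved}
Assume that $W$ has no zero in $D$ and that $\de_zv\not\equiv0$. Then $v$ is as in \textnormal{(d)} or \textnormal{(e)} of Theorem \ref{thm:local}.

If moreover $K_x$ takes both signs for some $x\in D$, which is the case whenever $q(x)>0$, then $v$ has the form \eqref{eq:typed} with real data. In that case the fields $w_\pm:=f_\pm(k_\pm\cdot x)k_\pm^\perp$ satisfy
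\begin{equation}\label{eq:Kwaves}
 K_x\big(\alpha w_+(x)+\beta w_-(x)\big)=\alpha\beta\,W(x),\qquad \alpha,\beta\in\R,\quad x\in D .
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:straight}
Assume that $W\equiv0$ in $D$, that $g$ has no zero in $D$, and that $z\mapsto v(x,z)$ is non-constant for every $x\in D$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
 \item If $q$ has no zero in $D$, then $S:=g/q$ has the form $\mu x+s_0$, and $S\cdot\nabla v=v$.
 \item If $q\equiv0$ in $D$, then $S:=g/|g|^2$ has the form $\mu x+s_0$, and $S\cdot\nabla v=0$.
\end{enumerate}
\end{proposition}

\subsection{A Linear System for Flows with Given Pressure}
Both propositions rely on the following identities.

\begin{lemma}\label{lem:linear}
Let $v$ be a smooth planar steady flow with pressure $p$. Write $A:=(\de_jv_i)_{ij}$, and denote $v\cdot\nabla$ by a dot. Then
\begin{equation}\label{eq:riccati}
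 Av=-g,\qquad \det A=q,\qquad A^2=-q\,\mathrm{Id},\qquad \dot A=q\,\mathrm{Id}-M .
\end{equation}
Moreover, $v$ solves the linear system
\begin{equation}\label{eq:linear}
 \tr A=0,\qquad Ag=qv,\qquad \tr(AM)=v\cdot\nabla q,
\end{equation}
and satisfies the pointwise constraint
\begin{equation}\label{eq:conic}
 K_x(v(x))=W(x).
\end{equation}
\end{lemma}

\begin{proof}
The Euler equations say that $Av=-g$ and $\tr A=0$. Differentiating the first gives $\dot A+A^2=-M$. By Cayley--Hamilton $A^2=-(\det A)\mathrm{Id}$, so taking the trace yields $\det A=q$. This proves \eqref{eq:riccati}.

It follows that $Ag=-A^2v=qv$. Differentiating $\tr A^2=-2q$ along $v$, we find $\dot q=-\tr(A\dot A)=\tr(AM)$. This proves \eqref{eq:linear}.

Finally we differentiate $Ag=qv$ along $v$, using $\dot g=Mv$ and $\dot v=-g$:
\[
 qg-Mg+AMv=\dot q\,v-qg .
\]
We take the wedge product with $g$. Since $AMv\wedge g=-AMv\wedge Av=q\,(v\wedge Mv)$, the result is $-W+q\,(v\wedge Mv)=\dot q\,(v\wedge g)$, which is \eqref{eq:conic}.
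\end{proof}

The second equation in \eqref{eq:linear} contains the classical fact that the direction of a planar steady flow is constant along the gradient lines of its pressure. We will also use the following standard observation, in a complex version.

\begin{lemma}\label{lem:shear}
Let $w:D\to\CC^2$ be smooth and nowhere zero, with $\nabla\cdot w=0$ and $w\cdot\nabla w=0$. Then $w=\varphi\,k^\perp$ for a constant $k\in\CC^2\setminus\{0\}$ and a function $\varphi$ with $k^\perp\cdot\nabla\varphi=0$. If $w$ is real, $k$ and $\varphi$ can be taken real.
\end{lemma}

\begin{proof}
A traceless $2\times2$ matrix that annihilates a vector $w\neq0$ has its range in $\CC w$, as one sees by completing $w$ to a basis. Thus $w\wedge\de_jw=0$ for $j=1,2$, and the line $\CC w(x)$ is constant. The equation for $\varphi$ is $\nabla\cdot w=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:curved}}
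\subsubsection{A plane of steady flows}
Let $\V$ be the real vector space of all smooth vector fields on $D$ that solve \eqref{eq:linear}. By Lemma \ref{lem:linear}, it contains every layer. Note that $W\neq0$ implies $g\neq0$.

At each point, the linear map $A\mapsto(\tr A,Ag,\tr(AM))$ from $2\times2$ matrices to $\R^4$ is invertible. Indeed, if $\tr A=0$ and $Ag=0$, then $A\xi=t(\xi\wedge g)g$ for some $t\in\R$, and then $\tr(AM)=tW$. So \eqref{eq:linear} expresses all first derivatives of $w\in\V$ as linear functions of $w$ with smooth coefficients. By uniqueness for linear ODEs along segments, the evaluation map $\V\to\R^2$ is injective at every point of $D$. In particular $\dim\V\leq2$.

The layers form a non-constant continuous curve in $\V$, so there are infinitely many of them. They all satisfy $v\cdot\nabla v=-g\neq0$, so two proportional layers agree up to sign. Hence there are three pairwise linearly independent layers $v^1,v^2,v^3$. It follows that $\dim\V=2$ and that evaluation at any point is an isomorphism.

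A quadratic form on a plane can be prescribed arbitrarily on three pairwise independent vectors, and is determined by these values. Let $Q$ be the quadratic form on $\V$ with $Q(v^j)=1$ for $j=1,2,3$. Then
\begin{equation}\label{eq:Q}
 w\cdot\nabla w=-Q(w)\,g,\qquad K_x(w(x))=Q(w)\,W(x)\qquad\text{for all }w\in\V .
\end{equation}
Indeed, at each $x$ both sides of either identity are quadratic in $w$, and they agree on $v^1,v^2,v^3$ by Lemma \ref{lem:linear}. Thus every element of $\V$ is a steady flow, and every layer satisfies $Q=1$. The identities \eqref{eq:Q} extend to the complexification of $\V$. Since $Q$ takes a positive value, it is indefinite, positive definite, or positive semidefinite of rank one.

\subsubsection{The non-degenerate cases}
If $Q$ has rank two, we choose a basis $w_\pm$ of the complexification with
\[
 Q(\alpha w_++\beta w_-)=\alpha\beta .
\]
We take $w_\pm$ real if $Q$ is indefinite, and $w_-=\overline{w_+}$ if $Q$ is definite. Then $v=a(z)w_++a(z)^{-1}w_-$, where $a$ is real in the first case and $|a|=1$ in the second.

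The vectors $w_\pm(x)$ are independent at every point, and $w_\pm\cdot\nabla w_\pm=0$ by \eqref{eq:Q}. Lemma \ref{lem:shear} gives $w_\pm=\varphi_\pm k_\pm^\perp$ with $k_\pm$ independent, $\varphi_\pm$ nowhere zero, and $k_\pm^\perp\cdot\nabla\varphi_\pm=0$. In the real case this means that $\varphi_\pm=f_\pm(k_\pm\cdot x)$. In the definite case we may take $k_-=\overline{k_+}$. Then $x\mapsto k_\pm\cdot x$ is a real isomorphism onto $\CC$, and the equation for $\varphi_\pm$ is the Cauchy--Riemann equation in this variable. So the same formula holds with $f_\pm$ holomorphic.

The vorticity of $w_\pm$ is $(k_\pm\cdot k_\pm)f_\pm'$. For $w=w_++w_-$ we therefore have
\begin{equation}\label{eq:curl}
 \curl(w\cdot\nabla w)=w\cdot\nabla\curl w=(k_+\wedge k_-)\big[(k_-\cdot k_-)f_+f_-''-(k_+\cdot k_+)f_-f_+''\big].
\end{equation}
This vanishes by \eqref{eq:Q}, so
\[
 (k_+\cdot k_+)\frac{f_+''}{f_+}=(k_-\cdot k_-)\frac{f_-''}{f_-}=:\lambda .
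\]
The function $\lambda$ is annihilated by both $k_+^\perp\cdot\nabla$ and $k_-^\perp\cdot\nabla$, so it is constant. It is real also in the definite case, where the two expressions for it are conjugate. This gives (d).

By \eqref{eq:Q}, the form $K_x$ takes both signs exactly when $Q$ is indefinite, and in that case \eqref{eq:Kwaves} holds. Since $K_x(v)=W$ and $K_x(g)=-qW$, this happens whenever $q(x)>0$.

\subsubsection{The rank one case}
Here we choose a basis of $\V$ with $Q(\alpha w_0+\beta w_1)=\alpha^2$. By continuity in $z$, we may fix the sign of $w_0$ so that $v=w_0+a(z)w_1$. By \eqref{eq:Q},
\begin{equation}\label{eq:cross}
 w_1\cdot\nabla w_1=0,\qquad w_0\cdot\nabla w_1+w_1\cdot\nabla w_0=0 .
\end{equation}
After a rotation, Lemma \ref{lem:shear} gives $w_1=(0,f(x_1))$ with $f$ nowhere zero. Writing $w_0=(r,s)$, the second equation in \eqref{eq:cross} reads
\[
 f\,\de_2r=0,\qquad rf'+f\,\de_2s=0 .
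\]
Thus $r=r(x_1)$. Since $\de_2s=-r'$, we get $rf'=fr'$, so $r$ is a constant multiple of $f$. The constant is not zero because $w_0(x)$ and $w_1(x)$ are independent, and by rescaling $w_1$ we may assume that $r=f$. Then $s=h(x_1)-x_2f'(x_1)$ for some function $h$, and
\begin{equation}\label{eq:curl2}
 \curl(w_0\cdot\nabla w_0)=(fh''-f''h)+x_2\,(f'f''-ff''').
\end{equation}
This vanishes, so $\lambda:=f''/f$ is constant and $h''=\lambda h$. This gives (e). \qed

\subsection{Proof of Proposition \ref{prop:straight}}
We first show that $K_x=0$ for all $x\in D$. Otherwise $K_x\neq0$ on some open set, where it has at most two null lines. By \eqref{eq:conic} the vector $v(x,z)$ lies on one of them, and it is never zero because $Av=-g\neq0$. Fix $z_0\in I$ and set $w:=v(\cdot,z_0)$. By continuity in $z$, on this open set we have $v=\sigma w$ for a smooth function $\sigma(x,z)>0$. Incompressibility gives $w\cdot\nabla\sigma=0$, so that
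\[
 -g=v\cdot\nabla v=\sigma^2\,w\cdot\nabla w=-\sigma^2g .
\]
Thus $\sigma\equiv1$, contradicting the assumption that $v(x,\cdot)$ is non-constant.

In case (i) we have $K_x(\xi)=q^2\,\xi\wedge(\xi\cdot\nabla)S$. Hence the Jacobian matrix of $S$ equals $\mu(x)\mathrm{Id}$ for a scalar function $\mu$. Then $\de_2\mu=\de_1\de_2S_1=0$ and $\de_1\mu=\de_2\de_1S_2=0$, so $S=\mu x+s_0$. The identity $S\cdot\nabla v=v$ is $Ag=qv$.

In case (ii) we identify $\R^2$ with $\CC$. The function $G:=g_1-ig_2$ is holomorphic and nowhere zero. The vectors $g$, $Mg$ and $S$ correspond to $\overline G$, $\overline{G'}G$ and $1/G$, respectively. Therefore
\[
 0=W=\operatorname{Im}\big(G'\,\overline G^{\,2}\big)=-|G|^4\operatorname{Im}\,(1/G)' .
\]
So $(1/G)'$ is a real constant $\mu$, that is, $S=\mu x+s_0$. Again $Ag=qv$ gives $S\cdot\nabla v=0$. \qed

\subsection{Proof of Theorem \ref{thm:local}}
Every non-empty open subset of $\Omega$ contains a cylinder $D\times I$ on which each of $v$, $\de_zv$, $g$, $W$ and $q$ vanishes either identically or nowhere. If $\de_zv\equiv0$ we are in case (a). Otherwise $v$ and $\de_zv$ have no zeros. If then $g\equiv0$, Lemma \ref{lem:shear} gives (b). If $g\neq0$ and $W\equiv0$, Proposition \ref{prop:straight} gives (c). If $W\neq0$, Proposition \ref{prop:curved} gives (d) or (e).

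Conversely, the fields in (d) and (e) are divergence-free. In case (d), $v\cdot\nabla v=w_+\cdot\nabla w_-+w_-\cdot\nabla w_+$. In case (e), \eqref{eq:cross} holds and $v\cdot\nabla v=w_0\cdot\nabla w_0$. These expressions do not depend on $z$, and they are curl-free by \eqref{eq:curl} and \eqref{eq:curl2}. They are thus gradients of functions of $x\in D$. \qed

\section{Rigidity on Flat Tori}\label{sec:rigid}
Let $(U,p)$ be a smooth layered solution on $\T^3_\Lambda$. We lift it to $\R^3$ and rotate so that $U=(v,0)$ and $p=p(x)$. All derivatives of $U$ are bounded. We keep the notation of Section \ref{sec:local} and introduce the open set
\[
 E:=\{x\in\R^2:\ g(x)\neq0\ \text{ and }\ z\mapsto v(x,z)\text{ is not constant on }\R\}.
\]
The two alternatives of Theorem \ref{thm:rigid} correspond to whether $E$ is empty or not.

\begin{lemma}\label{lem:empty}
If $E=\emptyset$, then alternative \textnormal{(ii)} of Theorem \ref{thm:rigid} holds.
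\end{lemma}

\begin{proof}
Let $\eta:=\de_zv$. On the open set $\{\eta\neq0\}\subset\R^3$ we have $g=0$, and hence $M=0$ and $q=0$. By \eqref{eq:riccati}, there $Av=0$, $A^2=0$ and $\dot A=0$.

Differentiating \eqref{eq:layered} in $z$ gives $\dot\eta=-A\eta$ everywhere. A trajectory of $U$ that starts in $\{\eta\neq0\}$ therefore stays in this set, and along it $\eta(t)=\eta(0)-tA\eta(0)$. Since $\eta$ is bounded, $A\eta=0$.

It suffices to find, in any ball, a smaller ball on which $e\cdot\nabla U=0$ for some $e\neq0$. If $\eta\equiv0$ on the ball, we take $e=e_3$. Otherwise we shrink the ball so that $\eta$ and $v$ have no zeros, and $A$ vanishes either identically or nowhere. If $A\equiv0$, any horizontal $e$ will do. If $A\neq0$, its kernel and its range both equal $\R v$. Then $\de_1v$, $\de_2v$ and $\eta$ are all parallel to $v$. So $v$ has a constant direction $e$, and $e\cdot\nabla v=Ae=0$.
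\end{proof}

\begin{lemma}\label{lem:seed}
If $E\neq\emptyset$, there is a point $x_0\in E$ with $q(x_0)>0$ and $W(x_0)\neq0$.
\end{lemma}

\begin{proof}
By \eqref{eq:linear} we have $g\cdot\nabla v=qv$. Along an integral curve of $g$, all layers are therefore multiplied by one and the same positive factor. Hence $E$ is invariant under the flow of $g$.

The set $E\times\R$ is $\Lambda$-periodic and defines an open set $\mathcal{E}\subset\T^3_\Lambda$. It is invariant under the flow of $\e^{-p}\nabla p$, which has the same orbits as that of $\nabla p$. Differentiating its volume along this flow, we obtain
\[
 0=\int_{\mathcal{E}}\nabla\cdot(\e^{-p}\nabla p)=\int_{\mathcal{E}}\e^{-p}\big(2q-|g|^2\big).
\]
Since $g\neq0$ on $E$, the open set $E_+:=E\cap\{q>0\}$ is not empty.

Suppose that $W\equiv0$ on $E_+$, and let $C$ be a component of $E_+$. By Proposition \ref{prop:straight}(i) and connectedness, there is a single affine field $S=\mu x+s_0$ with $g=qS$ and $AS=v$ on $C$. Differentiating the last identity gives $S\cdot\nabla A=(1-\mu)A$. Since $q=\det A$, also $S\cdot\nabla q=2(1-\mu)q$.

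Let $\gamma:\R\to\R^2$ be an integral curve of $S$ with $\gamma(0)=y\in C$. As long as it stays in $C$,
\[
 v(\gamma(t),z)=\e^{t}v(y,z),\qquad q(\gamma(t))=\e^{2(1-\mu)t}q(y),\qquad g(\gamma(t))=\e^{(2-\mu)t}g(y).
\]
By continuity these formulas would still hold at a first exit time, and they would show that the exit point lies in $E_+$. This is impossible for a boundary point of $C$. Thus $\gamma(t)\in C$ for all $t\geq0$, and $v$ is unbounded, a contradiction.
\end{proof}

The next lemma propagates the local formula of Proposition \ref{prop:curved}. Some care is needed, since $v$ is not assumed to be analytic and the system \eqref{eq:linear} degenerates where $W=0$.

\begin{lemma}\label{lem:continuation}
If $E\neq\emptyset$, then $v$ is given on all of $\R^3$ by \eqref{eq:typed} with real data.
\end{lemma}

\begin{proof}
Let $x_0$ be as in Lemma \ref{lem:seed}. By Proposition \ref{prop:curved}, there is a disc $D$ around $x_0$ such that $v$ is given by \eqref{eq:typed} with real data on $D\times\R$. The profiles $f_\pm$ solve linear ODEs with constant coefficients, so the same formula defines a field $\tilde v$ on $\R^3$ whose layers are analytic on $\R^2$. We have to show that $v=\tilde v$.

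Through $g=-v\cdot\nabla v$, the quantities \eqref{eq:notation} and \eqref{eq:K} are polynomials in the derivatives of any one layer. Let $\tilde W$ and $\tilde K$ be the corresponding quantities for $\tilde v$. By analyticity they satisfy \eqref{eq:Kwaves} on all of $\R^2$. Consequently
\begin{equation}\label{eq:indef}
 \det\tilde K_x<0\qquad\text{wherever }\tilde W(x)\neq0 .
\end{equation}
We also fix $z_1,z_2$ with $v(x_0,z_1)\neq v(x_0,z_2)$.

Consider a ray $x(t)=x_0+te$, $t\geq0$. Let $T$ be the set of those $t$ for which $v(\cdot,z)-\tilde v(\cdot,z)$ vanishes to infinite order at $x(t)$, for every $z$. This set is closed and contains $0$. It is enough to show that $t_*\in T$ implies $(t_*,t_*+\delta)\subset T$ for some $\delta>0$.

Along the ray, the three functions
\[
 W,\qquad \det K,\qquad |v(\cdot,z_1)-v(\cdot,z_2)|^2
\]
have the same Taylor series at $t_*$ as their counterparts for $\tilde v$. These counterparts are analytic in $t$ and non-zero at $t=0$, so none of the series is zero. On some interval $J=(t_*,t_*+\delta)$, each of the three functions and its counterpart are therefore non-zero and of the same sign. By \eqref{eq:indef}, for $t\in J$ we thus know that $W(x(t))\neq0$, that $K_{x(t)}$ takes both signs, and that $v(x(t),\cdot)$ is not constant.

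Proposition \ref{prop:curved} now applies in a small disc around each point $x(t)$, $t\in J$, and gives \eqref{eq:typed} with real data there. So for fixed $z$, near each of these points the layer $v(\cdot,z)$ coincides with a field that is analytic on all of $\R^2$. By the identity theorem and the connectedness of $J$, this field $\hat v_z$ is the same for all $t\in J$. Letting $t\downarrow t_*$, we see that $\hat v_z$ has the same Taylor series at $x(t_*)$ as $v(\cdot,z)$, and hence as $\tilde v(\cdot,z)$. Thus $\hat v_z=\tilde v(\cdot,z)$, and $J\subset T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
By Lemma \ref{lem:empty} we may assume that $E\neq\emptyset$. Then Lemma \ref{lem:continuation} gives \eqref{eq:typed} on $\R^3$ with real data, and we normalize $|k_\pm|=1$. Since $E\neq\emptyset$, the function $a$ is not constant and $g\not\equiv0$. In particular neither $f_+$ nor $f_-$ vanishes identically.

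Taking the dot product of $v$ with $k_\mp$ shows that $f_\pm$ is bounded on $\R$. This excludes $\lambda>0$. If $\lambda=0$, both profiles are constant, so $g\equiv0$, which is also excluded. Hence $\lambda=-\kappa^2<0$, and $f_\pm$ are sinusoids of frequency $\kappa$.

The function $a$ has no zeros, so it has a fixed sign. As $k_\pm$ are independent, a translation in $x$ shifts the two phases by arbitrary amounts. We can thus write $v$ in the form \eqref{eq:twowave} with $k=\kappa k_+$, $l=\kappa k_-$, and with positive, non-constant amplitudes whose product is constant. This is alternative (i).

If $U$ is analytic, the identity $e\cdot\nabla U=0$ extends from an open set to the whole torus, which gives the last claim. \qed

\subsection{Proof of Corollary \ref{cor:lattice}}
Let $\Lambda^*:=\{m\in\R^3:m\cdot\ell\in2\pi\Z\text{ for all }\ell\in\Lambda\}$. If $\Lambda$ contains a rectangular lattice $\Lambda_0$ of full rank, then $\Lambda^*$ has finite index in the rectangular lattice $\Lambda_0^*$, and so contains a multiple of it. The same holds with $\Lambda$ and $\Lambda^*$ exchanged. The condition in the corollary is therefore equivalent to the same condition on $\Lambda^*$.

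Assume that $m_1,m_2,m_3\in\Lambda^*$ are non-zero and mutually orthogonal. We take the $z$-axis along $m_3$ and set
\[
 k=m_1+m_2,\qquad l=m_1-m_2,\qquad a(z)=b(z)^{-1}=\e^{\sin(|m_3|z)} .
\]
Then \eqref{eq:conditions} holds, and $U$ and $p$ are $\Lambda$-periodic. By Propositions \ref{prop:solution} and \ref{prop:symmetry}, this is an analytic steady flow without continuous symmetry.

Conversely, by Theorem \ref{thm:rigid} an analytic layered flow on $\T^3_\Lambda$ without continuous symmetry has the form \eqref{eq:twowave} in suitable coordinates. Its Bernoulli function is not constant, by Proposition \ref{prop:solution}. The component $U\cdot l$ is a non-zero multiple of $a(z)\sin(k\cdot x)$, so this function is $\Lambda$-periodic. Since $a>0$, the sign of $\sin(k\cdot x)$ is $\Lambda$-periodic as well, which forces $k\in\Lambda^*$. In the same way $l\in\Lambda^*$.

It follows that $a(z+\ell_3)=a(z)$ for all $\ell\in\Lambda$. As $a$ is continuous and not constant, the numbers $\ell_3$ form a discrete group $L\Z$, with $L>0$ because $\Lambda$ spans $\R^3$. Then $k+l$, $k-l$ and $(2\pi/L)e_3$ are mutually orthogonal non-zero vectors of $\Lambda^*$. \qed

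\end{document}
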